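\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{mathpazo}
\usepackage{mathrsfs}
\usepackage{amssymb, amsmath}
\usepackage{enumitem}

\newcommand{\sB}{\mathscr B}
\newcommand{\sE}{\mathscr E}
\newcommand{\sM}{\mathscr M}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\se}{\subseteq}
\newcommand{\fhi}{\varphi}
\newcommand{\lra}{\longrightarrow}
\newcommand{\inv}{^{-1}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rem*}{Remark}

\begin{document}

\title{A theme by Higman and a question by Kazhdan}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinite finitely generated simple groups whose cohomology vanishes in every positive degree for all unitary representations, and even for all uniformly bounded representations on super-reflexive spaces. Some of them are not of type $\FP_2$ over any field. This answers a question of Kazhdan: property $(T_n)$ does not imply $\FP_n(\QQ)$ for any $n\geq 2$.
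\end{abstract}
\maketitle

\section{Introduction}
In 1967, D.~Kazhdan introduced property~(T) as a means of proving that certain groups are finitely generated~\cite{Kazhdan}. For a countable group $G$, this property is equivalent~\cite[\S2.12]{BHV} to the case $n=1$ of the condition
\begin{equation}\label{eq:Tn}
\HH^q(G,V)=0 \quad\text{for all $1\leq q\leq n$ and all unitary representations $V$.}
\end{equation}
U.~Bader and R.~Sauer call this condition $[T_n]$, and write $(T_n)$ when it is only required of representations without invariant vectors~\cite{BS1}; see also~\cite{DGLT}. Finite generation is likewise the first term of a sequence: $G$ is of type $\FP_n(\FF)$, for a field $\FF$, if the trivial $\FF G$-module has a projective resolution which is finitely generated up to degree~$n$. Kazhdan has asked whether his theorem persists in higher degrees~\cite[\S2.1]{BS2}:
\begin{center}
\emph{Does $(T_n)$ imply $\FP_n(\QQ)$?}
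\end{center}
In recording this question, Bader and Sauer announce higher Kazhdan groups that are not finitely presented, but they point out that these are still of type $\FP_\infty(\QQ)$. We shall see that the answer is negative for every $n\geq 2$, and that a single group accounts for all $n$ at once: it has $[T_n]$ for all $n$ without being of type $\FP_2(\QQ)$.

\bigskip
The familiar sources of~\eqref{eq:Tn} for $n\geq2$ are buildings and symmetric spaces~\cite{Garland,DJ,BS1}, and they provide each group with a finite range of degrees only. To our knowledge, no infinite countable group was known to satisfy~\eqref{eq:Tn} for all $n$. On the other hand, relatives of Thompson's groups often have vanishing homology in all positive degrees for \emph{one} choice of coefficients, trivial~\cite{SW} or regular~\cite{ST}. Recently, Sauer and Schesler proved that the Brin--Thompson groups of large dimension have property~(T)~\cite{SS}. Our groups belong to this extended family. They also allow for all super-reflexive coefficients, as higher rank lattices do in degree one~\cite{Lafforgue,Oppenheim,dLdlS}.

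\bigskip
The plan resembles that of N.~Monod's variations~\cite{Monod} on Higman's group~\cite{Higman51}. Monod works with a block containing ``passive'' and ``active'' elements. A Kazhdan property ensures that little of the passive part survives in a Haagerup quotient, and Higman's doubling relation $hth\inv=t^2$ destroys what is left. Since the blocks are glued in a circle, with each active element being passive somewhere else, the entire quotient collapses.

We subject cohomology classes, rather than quotients, to a loosely analogous treatment. The passive part will be a diagonal in infinitely many copies of a group, and the active elements $t,h$ will shift and double the labels of these copies. Property~(T) localises a class on the passive part and the doubling then destroys it. The circle is closed in a single step: the group being copied is the whole group.

\bigskip\noindent
\textbf{Disclaimer.}
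Several ingredients are borrowed. Infinite repetition is a classical way to kill homology with trivial coefficients~\cite{Mather,HM}, and Lemma~\ref{lem:detect} follows the pattern of Quillen's homological stability argument (cf.~\cite{SW}). Ergodic averages over a commuting subgroup, limits of affine actions and bounded generation are familiar from Y.~Shalom's work~\cite{Shalom99,Shalom00}. Relations conjugating a product of two copies of an element to a single copy also play a r\^ole in~\cite{SS}. The groups in~1.B are modelled on the twisted Brin--Thompson groups of Belk--Zaremsky~\cite{BZ}, and their lack of finiteness is detected by a quasi-retraction as in~\cite{Alonso,SWZ,BZ}. What we add is the treatment of arbitrary coefficients in Lemmas~\ref{lem:double}, \ref{lem:one} and~\ref{lem:detect}, together with a finitely generated group to which it applies.

\bigskip\noindent
\textbf{1.A. Groups that repeat themselves.}
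Let $X$ be a non-empty set and let $\sE$ be a monoid of injections $X\to X$, to be called \emph{embeddings}. Let $G$ be the set of bijections in $\sE$. We make the following assumptions.

\begin{enumerate}[label=(E\arabic*)]
\item The images $eX$ of the embeddings, together with $\varnothing$, form a Boolean algebra $\sB$ of subsets of $X$ which separates points.\label{ax:Bool}
\item If $e,e'\in\sE$ and $eX\se e'X$, then $(e')\inv e\in\sE$.\label{ax:div}
\item If the images of $e_1,\ldots,e_r\in\sE$ partition $X$ and those of $e'_1,\ldots,e'_r\in\sE$ are pairwise disjoint, then the map $e$ defined by $ee_i=e'_i$ belongs to $\sE$.\label{ax:glue}
\item There is an identification $X=\NN\times X$ for which $\sE$ contains the maps\label{ax:rep}
$$p(x)=(0,x),\quad t(a,x)=(a+1,x),\quad h(a,x)=(2a,x),\quad \fhi(g)(a,x)=(a,gx)\ \ (g\in G).$$
\end{enumerate}

\noindent
By~\ref{ax:div}, $G$ is a group. The first three conditions only say that one can cut and paste; they hold in the setting of Thompson's group acting on the Cantor set. The last one provides the passive subgroup $\fhi(G)$ and the active maps $t,h$, which commute with it and satisfy Higman's relation in the form $ht=t^2h$.

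\begin{prop}\label{prop:rep}
Suppose that \ref{ax:Bool}--\ref{ax:rep} hold.

\begin{enumerate}[label=(\roman*)]
\item The group $G$ is infinite and simple.\label{pt:rep:simple}
\item If $G$ is finitely generated, then $\HH^n(G,V)=0$ for every $n\geq 1$ and every uniformly bounded representation of $G$ on a super-reflexive Banach space $V$.\label{pt:rep:van}
\end{enumerate}
\end{prop}

\begin{rem*}
This is ordinary cohomology, not reduced cohomology. Property~(T) is part of the conclusion, and its proof does not rely on any previously known Kazhdan group.
\end{rem*}

\bigskip\noindent
\textbf{1.B. A finitely generated example.}
The difficulty in meeting the hypothesis of~\ref{pt:rep:van} is that $\fhi$ keeps producing new elements. We overcome it by making $\fhi$ little more than a relabelling of coordinates.

Let $\Lambda$ be an infinite finitely generated group and let $S=\Lambda\times\NN$, which we picture as a family of rays. An injection $\iota\colon S\to S$ is \emph{admissible} if there are $\lambda\in\Lambda$ and a finitely supported function $m\colon\Lambda\to\ZZ$ such that
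\begin{equation}\label{eq:adm}
\iota(r,j)=(\lambda r,\ j+m(r))\quad\text{for all but finitely many $(r,j)\in S$.}
\end{equation}
A map $\NN\to\NN$ will be called \emph{affine} if it has the form $a\mapsto 2^ka+b$ with $k,b\in\NN$. Let $X=\NN^S$. Given an admissible injection $\iota$ and affine maps $(\ell_s)_{s\in S}$, all but finitely many of which are the identity, we define an injection $f\colon X\to X$ by
\begin{equation}\label{eq:brick}
f(x)_s=\begin{cases}\ell_s(x_{\iota\inv (s)}) & \text{if } s\in\iota(S),\\ \ell_s(0)&\text{otherwise.}\end{cases}
\end{equation}
These maps form a monoid $\sM$. Finally, $G_\Lambda$ consists of all permutations $g$ of $X$ for which there is a finite partition $X=f_1X\sqcup\cdots\sqcup f_rX$ with $f_i\in\sM$ and $gf_i\in\sM$ for all~$i$.

\begin{thm}\label{thm:G}
Let $\Lambda$ be an infinite finitely generated group.

\begin{enumerate}[label=(\roman*)]
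\item $G_\Lambda$ is a finitely generated simple group containing $\Lambda$.\label{pt:G:fg}
\item We have $\HH^n(G_\Lambda,V)=0$ for every $n\geq1$ and every uniformly bounded representation on a super-reflexive Banach space $V$. In particular, $G_\Lambda$ has $[T_n]$ for all $n$.\label{pt:G:van}
\item If $G_\Lambda$ is of type $\FP_2$ over some field, then so is $\Lambda$ over that field.\label{pt:G:FP}
\item The group $G_{\ZZ\wr\ZZ}$ is not of type $\FP_2$ over any field.\label{pt:G:Kazhdan}
\item Every countable group embeds into some $G_\Lambda$ which is not of type $\FP_2$ over any field. There are continuum many such groups $G_\Lambda$ up to isomorphism.\label{pt:G:many}
\end{enumerate}
\end{thm}

\noindent
Points~\ref{pt:G:van} and~\ref{pt:G:Kazhdan} together answer Kazhdan's question.

\bigskip\noindent
\textbf{Scholium.}
Kazhdan's argument succeeds in degree one because a failure of finite generation is witnessed by permutation modules, and these carry invariant scalar products. A failure of $\FP_2$ is witnessed by the relation module, and the theorem shows that unitary cohomology can overlook it completely.

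In the opposite direction, vanishing in all degrees is incompatible with too much finiteness. Indeed, a non-trivial group with a finite $K(\pi,1)$ cannot satisfy~\eqref{eq:Tn} for all $n$: its Euler characteristic would be $1$ according to its Betti numbers and $0$ according to its $\ell^2$-Betti numbers. We have not determined whether our construction can be modified to yield groups of type~F$_\infty$, or even finitely presented groups.

\bigskip\noindent
\textbf{Notation.}
The set $\NN$ contains $0$, and $[g,k]=gkg\inv k\inv$. If $\pi$ is a representation of $G$ on $V$, if $c\in\HH^n(G,V)$ and if $\alpha\colon G\to G$ is a homomorphism, then $\alpha^*c$ denotes the pull-back, which has coefficients in $\pi\circ\alpha$. Intertwining operators act on cohomology classes through the coefficients. Since inner automorphisms act trivially on cohomology~\cite[III.8]{Brown}, we have
\begin{equation}\label{eq:inner}
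(k\alpha k\inv)^*c=\pi(k)\,\alpha^*c\qquad(k\in G).
\end{equation}

\section{Proof of Proposition~\ref{prop:rep}}
We begin with cutting and pasting. Call $U\in\sB$ \emph{proper} if it is neither empty nor $X$, and call an embedding proper if its image is. Every non-empty set $eX\in\sB$ can be cut into any finite number of non-empty pieces in $\sB$, because $eX=ehX\sqcup ethX$. It also contains infinitely many disjoint ones, namely the sets $et^apX$. If $e,e'$ are embeddings with disjoint images, then~\ref{ax:glue} provides an involution $(e,e')\in G$ which exchanges $ex$ with $e'x$ for all $x$ and fixes all other points. In particular, $G$ is infinite.

For $U\in\sB$, let $G(U)$ be the subgroup fixing $X\setminus U$ pointwise. When $U$ is proper, we call $G(U)$ a \emph{corner}. Given $g\in G$ and $e\in\sE$, let $g^e$ be equal to $ege\inv$ on $eX$ and to the identity elsewhere. By~\ref{ax:div} and~\ref{ax:glue}, the map $g\mapsto g^e$ is an isomorphism $G\to G(eX)$. For the same reason, the group of elements preserving each part of a finite partition $X=\bigsqcup U_i$ in $\sB$ is the product of the $G(U_i)$, and $G$ is transitive on ordered partitions into a given number of non-empty parts. Moreover, if $e,e'$ are proper embeddings, then $e'=ke$ for some $k\in G$, so that $g^{e'}=kg^ek\inv$ for all~$g$. Thus all corners are conjugate.

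Fix once and for all a proper embedding $e_0$ and define the homomorphism
$$\delta\colon G\lra G,\qquad \delta(g)=\fhi(g)^{e_0}.$$
Let $u$ be any product of copies of $t$ and $h$, and choose $k_u\in G$ with $k_ue_0=e_0u$. We have $\fhi(g)u=u\fhi(g)$ and $\fhi(g)p=pg$. Hence $\delta(g)$ preserves the sets $e_0uX$ and $e_0pX$, and
\begin{equation}\label{eq:comp}
\text{its components in $G(e_0uX)$ and $G(e_0pX)$ are $k_u\delta(g)k_u\inv$ and $g^{e_0p}$ respectively.}
\end{equation}
Since $X=pX\sqcup tX$, it follows that
\begin{equation}\label{eq:hotel}
\delta(g)=g^{e_0p}\cdot k_t\delta(g)k_t\inv.
\end{equation}

\begin{lem}\label{lem:four}
Let $X=X_1\sqcup X_2\sqcup X_3$ be a partition into proper sets. Every element of $G$ is a product of four elements taken from the three corners $G(X\setminus X_i)$.
\end{lem}

\begin{proof}
Given $g\in G$, choose $i$ such that $A=X_1\cap g\inv X_i$ is non-empty, and choose $j\neq 1,i$. Both $A$ and $gA$ are strictly contained in $X\setminus X_j$, so that some $a\in G(X\setminus X_j)$ agrees with $g$ on $A$. Likewise, some $k\in G(X\setminus X_3)$ maps $X_1$ onto $A$. Then $b=k\inv a\inv gk$ fixes $X_1$ pointwise, and $g=akbk\inv$.
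\end{proof}

By~\eqref{eq:hotel}, every element of a corner is a commutator; hence $G$ is perfect. Simplicity now follows from another argument of Higman~\cite{Higman54}. Let $k\neq1$ belong to a normal subgroup. As $\sB$ separates points, there is a non-empty $U\in\sB$ disjoint from $kU$. We have $[[g,k],g']=[g,g']$ for all $g,g'\in G(U)$. Thus the normal subgroup contains the perfect group $G(U)$, hence all corners, hence~$G$. This proves~\ref{pt:rep:simple}.

\bigskip
For~\ref{pt:rep:van}, fix a finite symmetric generating set $\Sigma$ of $G$. By a \emph{module} we shall mean a linear isometric representation $\pi$ on a Banach space $V$ which is uniformly convex and uniformly smooth. Every representation as in~\ref{pt:rep:van} becomes a module after an equivalent renorming~\cite[Prop.~2.3]{BFGM}. Closed invariant subspaces of modules are modules.

We shall use the mean ergodic theorem of Alaoglu--Birkhoff~\cite{AB}: for every subgroup $K$ there is a projection $P_K$ onto the invariants $V^K$ which satisfies $P_K\pi(k)=P_K$ for $k\in K$ and lies in the strong closure of the convex hull of $\pi(K)$. In particular $\|P_K\|\leq 1$, and $P_K$ commutes with every bounded operator that commutes with $\pi(K)$. For a proper set $U$, we define
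$$R_U=P_{G(X\setminus U)}\,(1-P_{G(U)}).$$
This operator extracts the part of a vector that is affected by $U$ and by nothing else. A vector cannot have many large parts of this kind:

\begin{lem}\label{lem:small}
Let $V$ be a module. If $N$ is large enough, then $\sum_{i=1}^N\|R_{U_i}v\|\leq \frac N2\|v\|$ for all $v\in V$ and all pairwise disjoint proper sets $U_1,\ldots,U_N$.
\end{lem}

\begin{proof}
Suppose $\|v\|=1$ and define $v_0=v$, $v_i=P_{G(U_i)}v_{i-1}$. The norms $\|v_i\|$ are non-increasing. For $j<i$ we have $G(U_j)\se G(X\setminus U_i)$ and hence $R_{U_i}P_{G(U_j)}=R_{U_i}$. Therefore
$$\|R_{U_i}v\|=\|R_{U_i}v_{i-1}\|\leq\|v_{i-1}-v_i\|\leq 2.$$
Since $P_{G(U_i)}$ maps the midpoint of $v_{i-1}$ and $v_i$ to $v_i$, this midpoint has norm at least $\|v_i\|$. Uniform convexity thus provides $\eta>0$, depending on $V$ only, such that $\|v_{i-1}-v_i\|\geq1/4$ implies $\|v_i\|\leq\|v_{i-1}\|-\eta$. This can occur for at most $1/\eta$ indices. The sum is therefore at most $N/4+2/\eta$, and any $N\geq8/\eta$ will do.
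\end{proof}

We are going to prove the following statement by induction on $n$; it is vacuous for $n=1$.
\begin{equation}\label{eq:ind}
\HH^q(G,V)=0\quad\text{for all $0<q<n$ and all modules $V$.}\tag{$*_n$}
\end{equation}
Let us record what it implies for a product $Y=K\times K'$ with $K'\cong G$ and a module $V$ over~$Y$. By Hochschild--Serre~\cite{HS}, inflation $\HH^q(K,V^{K'})\to\HH^q(Y,V)$ is an isomorphism for $q<n$, and inflation and restriction form an exact sequence
\begin{equation}\label{eq:HS}
0\lra\HH^n(K,V^{K'})\lra\HH^n(Y,V)\lra\HH^n(K',V).
\end{equation}
As $V^{K'}$ is a direct summand of the $K$-module $V$, inflation followed by restriction to $K$ is injective. Consequently,
\begin{equation}\label{eq:inj}
\HH^n(Y,V)\lra\HH^n(K,V)\oplus\HH^n(K',V)\quad\text{is injective.}
\end{equation}

\begin{lem}[The doubling argument]\label{lem:double}
Let $n\geq1$. Assume~\eqref{eq:ind} and assume that $\HH^n(G,W)=0$ for all modules $W$ with trivial action. Let $V$ be any module and let $c\in\HH^n(G,V)$.

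If $n\geq2$, then $c$ vanishes on every corner. If $n=1$, this holds in reduced cohomology, that is, modulo pointwise limits of coboundaries.
\end{lem}

\begin{proof}
When $n=1$, all equalities between classes are understood in reduced cohomology; bounded intertwiners act there as well. Let $U$ be a proper set, write $K=G(U)$, $K'=G(X\setminus U)$, and let $\beta\colon G\to K\times K'$ be a homomorphism with first component $\alpha\colon G\to K$. Both $P_{K'}$ and $R_U$ intertwine $\pi\circ\beta$ with $\pi\circ\alpha$. We claim that
\begin{equation}\label{eq:local}
\alpha^*c\ =\ P_{K'}\,\alpha^*c\ =\ P_{K'}\,\beta^*c\ =\ R_U\,\beta^*c.
\end{equation}

By~\eqref{eq:inner}, the class $\alpha^*c$ is fixed by all convex combinations of elements of $\pi(K')$. For $n=1$, the first equality follows by passing to the strong limit. For $n\geq2$, consider the summand $V_0=\ker P_{K'}$ and a finite generating set $\Sigma'$ of $K'\cong G$. We have $\HH^0(K',V_0)=0$, and $\HH^1(K',V_0)=0$ by~\eqref{eq:ind}. Hence $v\mapsto(\pi(s)v-v)_{s\in\Sigma'}$ is a continuous bijection from $V_0$ onto the closed subspace of $V_0^{\Sigma'}$ formed by the cocycles, and so it is bounded below. By uniform convexity, the average $A$ of the operators $(1+\pi(s))/2$ over $s\in\Sigma'$ has norm $<1$ on~$V_0$. Thus $B=\sum_{j\geq0}A^j(1-P_{K'})$ is a bounded operator commuting with $\pi(K)$, and $1-P_{K'}=B(1-A)$. Since $1-A$ annihilates $\alpha^*c$, so does $1-P_{K'}$.

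For the second equality, restrict $c$ to $K\times K'$ and apply $P_{K'}$ to obtain a class with coefficients in $V^{K'}$. This class vanishes on $K'$ by our assumption on trivial modules. By~\eqref{eq:HS}, it is inflated from the quotient $K$, in which $\alpha$ and $\beta$ coincide. The third equality holds because the difference $P_{K'}P_K\,\beta^*c$ comes from the trivial module $V^{K\times K'}$. This proves the claim.

We apply~\eqref{eq:local} to $\beta=\delta$ and set $z=\delta^*c$. Choose $N=2^k$ as in Lemma~\ref{lem:small} and let $u$ range over the $N$ maps $t^bh^k$ with $0\leq b<N$. The sets $e_0uX$ are pairwise disjoint, since they correspond to the residue classes modulo $N$. By~\eqref{eq:inner}, \eqref{eq:comp} and~\eqref{eq:local}, we have $\pi(k_u)z=R_{e_0uX}\,z$ for each $u$. Therefore
$$z=Tz,\qquad\text{where}\quad T=\frac1N\sum_u\pi(k_u)\inv R_{e_0uX}.$$
The operator $T$ commutes with $\pi(\delta(G))$, and $\|T\|\leq1/2$ by Lemma~\ref{lem:small}. Thus $1-T$ is an invertible intertwiner and $z=0$. One more application of~\eqref{eq:comp} and~\eqref{eq:local}, this time with $U=e_0pX$, shows that the pull-back of $c$ under $g\mapsto g^{e_0p}$ is $R_Uz=0$. In other words, $c$ vanishes on one corner, and hence on all of them.
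\end{proof}

\begin{rem*}
For a unitary representation, the operators $R_U$ attached to disjoint sets are mutually orthogonal projections. A single doubling is then enough, as $N=2$ already gives $\|T\|\leq1/\sqrt2$.
\end{rem*}

In degree one, Lemma~\ref{lem:double} only provides almost fixed points, and only for corners. But a corner is again a copy of $G$, so that we can go around the circle as often as we like.

\begin{lem}[The circular argument]\label{lem:one}
We have $\HH^1(G,V)=0$ for every module $V$.
\end{lem}

\begin{proof}
We must find a fixed point for every affine isometric $G$-action on $V$. Choose a proper set $U$. By~\ref{ax:glue}, there is a proper embedding $e$ which is the identity on $U$. The endomorphism $\psi(g)=g^e$ maps $G$ onto a corner and satisfies $\psi(g)=g$ for all $g\in G(U)$. Given an affine isometric action, write
$$D_j(y)=\max_{s\in\Sigma}\|\psi^j(s)y-y\|\qquad(j\in\NN,\ y\in V).$$
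Since $G$ is perfect, Lemma~\ref{lem:double} applies with $n=1$. It shows that $\inf D_1=0$ for every affine isometric action on any uniformly convex and uniformly smooth space.

We claim that there is a constant $C$, depending on the Banach space $V$ but not on the action, such that for every $y\in V$ there is $y'\in V$ with
$$\|y'-y\|\leq C\,D_0(y)\quad\text{and}\quad D_1(y')\leq\tfrac12D_0(y).$$
Otherwise, after translating and rescaling, we obtain for every $i\in\NN$ an action on $V$ with $D_0(0)=1$ and with $D_1>1/2$ on the ball of radius $i$ around~$0$. In all these actions, the displacement of $0$ by a group element is bounded by its word length. Hence they define an affine isometric action on an ultrapower of $V$, which is again uniformly convex and uniformly smooth. There we have $D_1\geq1/2$ everywhere, a contradiction.

Now fix an action and a point $y_0$. We apply the claim successively to this action precomposed with $\psi^j$, for $j=0,1,2,\ldots$, and obtain points $y_j$ such that
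$$D_j(y_j)\leq2^{-j}D_0(y_0)\quad\text{and}\quad\|y_{j+1}-y_j\|\leq2^{-j}\,C\,D_0(y_0).$$
They converge to some point $y$. If $g\in G(U)$ has word length $L$ with respect to $\Sigma$, then
$$\|gy_j-y_j\|=\|\psi^j(g)y_j-y_j\|\leq L\,D_j(y_j)\lra0.$$
Thus $G(U)$ fixes $y$. It follows that every corner has bounded orbits, and so does $G$ by Lemma~\ref{lem:four}. The circumcentre of an orbit is a fixed point.
\end{proof}

In higher degrees, the passage from the corners to $G$ is provided by the next lemma.

\begin{lem}\label{lem:detect}
Let $n\geq2$ and assume~\eqref{eq:ind}. If $V$ is a module and $c\in\HH^n(G,V)$ vanishes on every corner, then $c=0$.
\end{lem}

\begin{proof}
Let $\Delta$ be the simplicial complex whose $i$-simplices are the chains $U_0\subsetneq\cdots\subsetneq U_i$ of proper sets. A subalgebra of $\sB$ with $r$ atoms spans a sphere of dimension $r-2$, and any finite subcomplex lies in such spheres with $r$ arbitrarily large. Hence $\Delta$ is contractible. The group $G$ is transitive on $i$-simplices; the stabiliser $Y_i$ of one of them fixes its vertices and is a product of $i+2$ corners. We thus have a spectral sequence~\cite[VII.7]{Brown}
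$$E_1^{i,q}=\HH^q(Y_i,V)\ \Longrightarrow\ \HH^{i+q}(G,V).$$
Its rows $0<q<n$ vanish by~\eqref{eq:ind} and repeated inflation. Its edge map $\HH^n(G,V)\to E_1^{0,n}$ is the restriction to $Y_0$, which annihilates $c$ by~\eqref{eq:inj}. It remains to prove that $E_2^{n,0}=0$. The row $q=0$ is the complex of $G$-equivariant simplicial cochains on $\Delta$ with values in $V$. Let then $\omega$ be an equivariant $n$-cocycle; we construct an equivariant primitive by coning off towards ``infinitely small'' sets.

Let $\tau=(U_1\subsetneq\cdots\subsetneq U_n)$ be an $(n-1)$-simplex. By a \emph{family} in $U_1$ we mean a countably infinite collection $(A_i)_{i\in I}$ of pairwise disjoint non-empty members of $\sB$ contained in $U_1$. Write $A_i=e_iX$. The involutions $(e_i,e_j)$ generate a copy $K$ of the finitary symmetric group of $I$, which fixes $\tau$ and permutes the vectors $v_i=\omega(A_i,\tau)$. The vector $\mu=P_Kv_i$ does not depend on $i$; we call it the \emph{mean} of the family. For a non-empty finite set $F\se I$, let $\mu_F$ be the average of the $v_i$ over $i\in F$. Then
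\begin{equation}\label{eq:mean}
\mu_F\lra\mu\quad\text{in norm as }|F|\to\infty.
\end{equation}
Indeed, given $\epsilon>0$, some convex combination of the $v_i$ is $\epsilon$-close to $\mu$. If $F$ contains the indices involved, then averaging this combination over the permutations of $F$ yields $\|\mu_F-\mu\|\leq\epsilon$. This suffices, because $\|\mu_F-\mu\|$ depends only on $|F|$.

By~\eqref{eq:mean}, the mean is unchanged when we pass to an infinite subfamily. Hence two families lying in disjoint subsets of $U_1$ have the same mean, namely that of their union. Call a family \emph{small} if it lies in some $B\in\sB$ with $B\subsetneq U_1$. Given small families lying in $B$ and $B'$, we can choose disjoint non-empty sets $C\se U_1\setminus B$ and $C'\se U_1\setminus B'$ in $\sB$. Comparing successively families in $B,C,C',B'$, we see that all small families have the same mean. We denote it by $\theta(\tau)$. Being independent of choices, the cochain $\theta$ is equivariant.

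Finally, let $U_0\subsetneq\cdots\subsetneq U_n$ be an $n$-simplex and let $(A_i)$ be a small family in $U_0$; it is also small in $U_1$. The cocycle identity reads
$$\omega(U_0,\ldots,U_n)=\sum_{j=0}^n(-1)^j\,\omega(A_i,U_0,\ldots,\widehat{U_j},\ldots,U_n).$$
Averaging over $i$ and applying~\eqref{eq:mean}, we conclude that $\omega=d\theta$.
\end{proof}

We can now complete the induction. Lemma~\ref{lem:one} is the statement $(*_2)$. Let $n\geq2$, assume~\eqref{eq:ind} and let $c\in\HH^n(G,V)$.

Suppose first that the action on $V$ is trivial, and let $U=e_0pX$. By~\eqref{eq:inj}, the restriction of $c$ to $G(U)\times G(X\setminus U)$ is the sum of the inflations of its restrictions to the two factors. In view of~\eqref{eq:hotel} and~\eqref{eq:inner}, this gives $\delta^*c=\alpha^*c+\delta^*c$, where $\alpha(g)=g^{e_0p}$. Thus $c$ vanishes on corners, and $c=0$ by Lemma~\ref{lem:detect}.

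Both assumptions of Lemma~\ref{lem:double} are now established. For a general module $V$, that lemma shows that $c$ vanishes on corners, and Lemma~\ref{lem:detect} again gives $c=0$. This proves $(*_{n+1})$ and hence Proposition~\ref{prop:rep}.

\section{Proof of Theorem~\ref{thm:G}}
We return to the setting of~1.B and first examine the admissible injections. They are stable under composition, and the element $\lambda=\lambda(\iota)$ of~\eqref{eq:adm} is multiplicative in $\iota$. If $\iota,\iota'$ are admissible with $\iota(S)\se\iota'(S)$, then $(\iota')\inv\iota$ is admissible. Counting points in long initial segments of finitely many rays shows that $S\setminus\iota(S)$ is finite, of cardinality $\sum_rm(r)$.

Let $\Gamma$ be the group of admissible bijections. It contains $\Lambda$, acting by left multiplication, and all finitary permutations of $S$. Let $\sigma$ be the admissible injection which shifts the ray $\{1\}\times\NN$ by one step and fixes everything else; its image misses only the point $o=(1,0)$. An admissible injection missing $k$ points has the form $\gamma\sigma^k$ with $\gamma\in\Gamma$, and every cofinite subset of $S$ is the image of such a map.

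The group $\Gamma$ is a variant of Houghton's groups~\cite{Houghton}, and it is finitely generated. Indeed, let $r$ range over a finite generating set of $\Lambda$ not containing $1$. Join the rays indexed by $1$ and $r$ to form a line, and let $\gamma_r\in\Gamma$ be the unit translation along this line. Together with the transposition of $(1,0)$ and $(1,1)$, it generates a group containing all finitary permutations of the line. Conjugating by $\Lambda$ and using the connectedness of its Cayley graph, we obtain all finitary permutations of $S$. The quotient of $\Gamma$ by the latter is the semi-direct product of $\Lambda$ with the augmentation ideal of $\ZZ\Lambda$. This ideal is generated as a $\Lambda$-module by the elements $\pm(1-r)$, which are the images of the~$\gamma_r$.

\medskip
The decomposition $S=\{o\}\sqcup\sigma(S)$ identifies $X$ with $\NN\times X$: the point $(a,x)$ has coordinate $a$ at $o$ and $x_s$ at $\sigma(s)$. The maps $p,t,h$ of~\ref{ax:rep} then belong to $\sM$, and so does $\Gamma$ acting by permutation of the coordinates. Every element of $\sM$ consists of some $\gamma p^k$ followed by finitely many affine maps in single coordinates, each of which is $\Gamma$-conjugate to some $t^bh^j$. Therefore \emph{the monoid $\sM$ is finitely generated}. Note also that $f\in\sM$ determines the injection $\iota$ in~\eqref{eq:brick}, since $\iota(s)$ is the only coordinate of $f(x)$ that depends on $x_s$. We thus obtain a homomorphism $\lambda\colon\sM\to\Lambda$.

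Call \emph{brick} a set $fX$ with $f\in\sM$. The bricks are exactly the products $\prod_sB_s$ where each $B_s$ is a point or a progression $2^k\NN+b$, and $B_s=\NN$ for almost all $s$. A non-empty intersection of two bricks is a brick, and the complement of a brick is a finite disjoint union of bricks. Hence the finite disjoint unions of bricks form a Boolean algebra $\sB$, which separates points. Furthermore,
\begin{equation}\label{eq:div}
\text{if $f,f'\in\sM$ and $fX\se f'X$, then $f=f'u$ for some $u\in\sM$.}
\end{equation}
Indeed, every coordinate which is constant on $f'X$ is constant on $fX$, so that $\iota(S)\se\iota'(S)$; and if $\ell,\ell'$ are affine with $\ell(\NN)\se\ell'(\NN)$, then $(\ell')\inv\ell$ is affine. It follows from~\eqref{eq:div} that the preimage of a brick under an element of $\sM$ is empty or a brick.

Say that a brick $fX$ is \emph{good} for an injection $e\colon X\to X$ if $ef\in\sM$. By~\eqref{eq:div}, this does not depend on the choice of $f$, and it passes to smaller bricks. Let $\sE$ be the set of injections for which $X$ has a finite partition into good bricks. Its bijective elements are those of $G_\Lambda$. We check the assumptions of~1.A.

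Let $e,e'\in\sE$ and fix a partition into bricks that are good for $e'$. After refining a partition for $e$, we can assume that $e$ maps each of its bricks into one of the former; these bricks are then good for $e'e$. Thus $\sE$ is a monoid. If $eX\se e'X$, we refine instead so that each brick $fX$ satisfies $efX\se e'f'X$ for some brick $f'X$ good for $e'$. Then $ef=e'f'u$ by~\eqref{eq:div}, so $(e')\inv ef\in\sM$; this is~\ref{ax:div}. In the situation of~\ref{ax:glue}, if a brick $B$ is good for both $e_i$ and $e'_i$, then $e_iB$ is a brick which is good for $e$; hence $e\in\sE$. Since $fX=fhX\sqcup fthX$, the set $X$ can be cut into any finite number of bricks. The images of the elements of $\sE$ are therefore exactly the non-empty members of $\sB$, which gives~\ref{ax:Bool}.

It remains to check that $\fhi(g)\in\sE$. For $f\in\sM$, the map $\fhi(f)\colon(a,x)\mapsto(a,fx)$ is again in~$\sM$: its injection fixes $o$ and equals $\sigma\iota\sigma\inv$ on $\sigma(S)$, and is therefore admissible. If the bricks $f_iX$ partition $X$ and are good for $g$, then the bricks $\fhi(f_i)X$ partition $X$ and are good for $\fhi(g)$, because $\fhi(g)\fhi(f_i)=\fhi(gf_i)$. This establishes~\ref{ax:rep}.

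\medskip
We now prove that $G=G_\Lambda$ is finitely generated, using the notation of Section~2. If $e,e'$ have disjoint images and $g\in G$, then
$$(eg,e')\,(e,e')=g^e\,(g^{e'})\inv.$$
Apply this to $\fhi(g)$, once with $e=e_0$ and once with $e=e_0t$, taking both times the same $e'$ with image $X\setminus e_0X$. We find that $g^{e_0p}=\fhi(g)^{e_0}(\fhi(g)^{e_0t})\inv$ is a product of four involutions of the form $(e,e')$. The set of these involutions is invariant under conjugation, and so it generates $G$ by Lemma~\ref{lem:four}.

Choose $d_1,d_2,d_3\in\sM$ whose images partition $X$. Let $G_0$ be the group generated by the involutions $(d_i,d_jf)$, where $i\neq j$ and $f$ ranges over a finite generating set of $\sM$ containing the identity. When $i,j,k$ are distinct, we have
$$(d_k,d_jf)\,(d_i,d_kf')\,(d_k,d_jf)=(d_i,d_jff').$$
By induction, $G_0$ contains $(d_i,d_jf)$ for all $i\neq j$ and all $f\in\sM$. Next, suppose that $d_if$ and $d_jf'$ have disjoint images, where $f,f'\in\sM$ and $i=j$ is allowed. For $k\neq i,j$, we have
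$$(d_if,d_jf')=(d_k,d_if)\,(d_k,d_jf')\,(d_k,d_if)\in G_0.$$
Finally, any $(e,e')$ is the product of the involutions $(ef,e'f)$ over the bricks $fX$ of a finite partition. If this partition is fine enough, then~\eqref{eq:div} shows that each factor is of the form just considered. Hence $G_0=G$. Points~\ref{pt:G:fg} and~\ref{pt:G:van} now follow from Proposition~\ref{prop:rep}.

\medskip
For~\ref{pt:G:FP}, let $g\in G$ and $x\in X$. Choose a brick $fX$ which contains $x$ and is good for $g$, and set
$$\lambda(g,x)=\lambda(gf)\,\lambda(f)\inv\in\Lambda.$$
This is unchanged if $f$ is replaced by $fu$, and hence it is independent of $f$ by~\eqref{eq:div}. For a given $g$ it takes only finitely many values, and choosing small enough bricks shows that $\lambda(g'g,x)=\lambda(g',gx)\lambda(g,x)$. Fix $x_0\in X$ and define $\rho\colon G\to\Lambda$ by $\rho(g)=\lambda(g,x_0)$. Then $\rho$ is the identity on $\Lambda$.

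Choose a finite generating set of $G$ containing one of $\Lambda$, and consider the corresponding Cayley graphs, with edges from $g$ to $sg$. The elements $\rho(sg)\rho(g)\inv=\lambda(s,gx_0)$ range over a finite set. Thus $\rho$ extends to a retraction of the graph of $G$ onto the graph of $\Lambda$ which sends edges to paths of bounded length.

Now let $\FF$ be a field. By Schanuel's lemma~\cite[VIII.4]{Brown}, a finitely generated group is of type $\FP_2(\FF)$ if and only if the $1$-cycles of its Cayley graph with coefficients in $\FF$ form a finitely generated module over the group algebra. Equivalently, these cycles are spanned over $\FF$ by loops of bounded length. Our retraction is surjective on $1$-cycles and maps loops of bounded length to loops of bounded length. This proves~\ref{pt:G:FP}.

\smallskip
For~\ref{pt:G:Kazhdan}, write $\ZZ\wr\ZZ=A\rtimes\ZZ$, where $A$ is free abelian on $(a_i)_{i\in\ZZ}$. By the Wang exact sequence, $\HH_2(\ZZ\wr\ZZ,\FF)$ contains the coinvariants of the shift on $\HH_2(A,\FF)=\bigwedge^2(A\otimes\FF)$. These have the infinite basis $(a_0\wedge a_j)_{j\geq1}$. Thus $\ZZ\wr\ZZ$ is not of type $\FP_2(\FF)$, and~\ref{pt:G:FP} applies.

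As for~\ref{pt:G:many}, any countable group embeds into a finitely generated group $\Lambda_0$~\cite{HNN}. The group $\Lambda=\Lambda_0\times(\ZZ\wr\ZZ)$ retracts onto $\ZZ\wr\ZZ$ and hence has infinite-dimensional second homology over every field. By~\ref{pt:G:fg} and~\ref{pt:G:FP}, the group $G_\Lambda$ is as required. There are continuum many finitely generated groups~\cite{Neumann37} and each $G_\Lambda$ contains only countably many of them, which gives the last assertion.

\end{document}
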